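\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator*{\E}{\mathbb E}
\renewcommand{\Pr}{\mathop{\mathbb P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\poly}{poly}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\iprod}[1]{\langle#1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

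\title{Anticoncentration Does Not Suffice\\ for Efficient List Decodable Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In list-decodable linear regression, a $\beta$-fraction of the examples follow a linear model with noise level $\sigma$ and the rest are arbitrary. The problem is statistically solvable, with error $O(c\sigma/\beta)$, when the covariates are anticoncentrated with constant $c$. The sum-of-squares algorithms of Raghavendra and Yau and of Karmalkar, Klivans and Kothari assume in addition that anticoncentration has a low-degree certificate. We show that this assumption cannot simply be dropped, whatever algorithm is used.
\begin{itemize}
\item \emph{NP-hardness.} For isotropic $c$-anticoncentrated covariates with $c$ above an absolute constant, error $\Omega(c\sigma\,\beta^{-\Omega(c^2)})$ is unavoidable in polynomial time unless $\mathsf{NP}=\mathsf{RP}$. This holds for every $\beta<1$ and for lists of any polynomial size.
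\item \emph{A computational threshold.} If the fraction $\eps$ of outliers is below a small multiple of $1/c^2$, then error $O(c\sigma)$ is achievable in polynomial time. Above that point the loss is exponential in $\eps c^2$.
\item \emph{Bounded moments.} Under the randomized Exponential Time Hypothesis, a polynomial gap to the statistical rate remains even when all moments of the covariates are certifiably bounded.
\end{itemize}
The reductions make the covariates anticoncentrated by adding noise, and cancel that noise on the inliers with further covariates whose coefficients are probabilistically checkable proofs.
\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that a $\beta$-fraction of a data set obeys a linear model $y\approx\iprod{X,\ell}$ and that an adversary supplies the rest. When $\beta\le 1/2$ the vector $\ell$ cannot be identified, and one asks for a short list of vectors, one of which is close to $\ell$. This is an instance of \emph{list-decodable learning} \cite{BBV08,CSV17}.

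Raghavendra and Yau \cite{RY19} and Karmalkar, Klivans and Kothari \cite{KKK19} gave the first polynomial-time algorithms for this problem. Both papers identify \emph{anticoncentration} as the relevant property: the inlier covariates should not crowd near any hyperplane through the origin. Anticoncentration is sufficient for a short list to exist, and some form of it is necessary \cite{KKK19}. The algorithms need more, namely a low-degree sum-of-squares (SoS) \emph{proof} of anticoncentration. Given such a proof, the algorithm of \cite{RY19} attains error $O(\sigma/\beta^{3/2})$, where $\sigma$ is the noise level. The same requirement reappears in later work on subspace recovery and covariance estimation \cite{BK21,IK22}.

Is the certificate only a device of the analysis? There is some reason to hope so. The analogous requirement for concentration turned out to be automatic for all subgaussian distributions \cite{DHPT25}, and certificates of anticoncentration are now known well beyond the Gaussian \cite{BKRTV24}. Also, the usual NP-hardness proofs for noisy linear systems produce sparse equations, which are far from anticoncentrated.

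We show that the answer is no. There are anticoncentrated distributions on which $\ell$ is statistically determined to high accuracy, but on which even a crude estimate of $\ell$ is NP-hard to find.

\paragraph{Our Results.}
We work with the following model.

\begin{definition}\label{def:model}
A random vector $X\in\R^d$ is \emph{$c$-anticoncentrated} if $\E XX^T\preceq I$ and
\[
\Pr\big[\,|\iprod{X,v}|\le t\,\big]\le ct\qquad\text{for all unit vectors $v$ and all $t>0$.}
\]
A \emph{$(\beta,c,\sigma)$-instance with target $\ell$} is a distribution $\beta P_{\rm in}+(1-\beta)P_{\rm out}$ on pairs $(X,y)$. Under $P_{\rm in}$, the vector $X$ is $c$-anticoncentrated and the noise $r=y-\iprod{X,\ell}$ satisfies $\E r^2\le\sigma^2$. The distribution $P_{\rm out}$ is arbitrary.
\end{definition}

The standard Gaussian is $1$-anticoncentrated. The small-ball bound implies the uncertified form of anticoncentration defined in \cite{RY19}. An algorithm receives independent samples from the instance, so our adversary is weaker than the one in \cite{RY19,KKK19}. The parameters $\beta,c,\sigma$ are constants known to the algorithm, and the exponent of its running time may depend on them.

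\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $\beta\in(0,1)$ and $c\ge C$. Let
\[
\sigma=\frac{C}{c}\,\beta^{\,c^2/C}.
\]
Suppose that a randomized polynomial-time algorithm, given samples from any $(\beta,c,\sigma)$-instance whose target $\ell$ is a unit vector, outputs with probability at least $1/2$ a list that contains a vector within distance $1/2$ of $\ell$. Then $\mathsf{NP}=\mathsf{RP}$.

This remains true if the inliers are promised to satisfy $\E X=0$, $\E XX^T=I$ and $\E r^4\le4(\E r^2)^2$.
\end{theorem}

The zero vector already has error $1$. The theorem also holds for Gaussian noise independent of the covariates, with $\sigma$ larger by a factor $O((1-\beta)^{-3/2})$ and a larger $C$ (Appendix~\ref{app:noise}). It should be compared with the following upper bounds, which use standard arguments.

\begin{theorem}\label{thm:upper}
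Consider a $(\beta,c,\sigma)$-instance with target $\ell$. Each of the following succeeds with probability at least $0.9$.
\begin{enumerate}
\item An inefficient algorithm uses $O(d/\beta^4)$ samples and outputs at most $4/\beta$ vectors, one of which is within distance $128\,c\sigma/\beta$ of $\ell$.
\item If $1-\beta\le1/(32c)^2$, an algorithm running in time $\poly(d,c)$ outputs a single vector within distance $64\,c\sigma$ of $\ell$.
\end{enumerate}
\end{theorem}

Two consequences follow, assuming $\mathsf{NP}\ne\mathsf{RP}$. First, fix any exponent $A$ and any $c>\max(C,\sqrt{AC})$, and let $\beta\to0$. The statistical error is $O(\sigma/\beta)$, but no polynomial-time algorithm guarantees error $O(\sigma/\beta^{A})$. So the guarantee of \cite{RY19} does not extend to all isotropic anticoncentrated distributions, even with a worse power of $\beta$.

Second, let $\eps=1-\beta\le1/2$ be the fraction of outliers and let $c\ge C$. Statistically, error $O(c\sigma)$ is possible throughout this range. In polynomial time, the best possible error is
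\[
O(c\sigma)\quad\text{if }\eps c^2\le 2^{-10},\qquad\text{and}\qquad \Omega\big(c\sigma\, e^{\eps c^2/C}\big)\quad\text{for all }\eps.
\]
This locates the point at which efficient estimation loses the statistical rate at $\eps=\Theta(1/c^2)$.

The covariates in Theorem~\ref{thm:main} have fourth moments that grow with the dimension, while \cite{RY19} also assume a certifiable bound on the fourth moment. Our last result shows that heavy tails are not the source of the difficulty.

\begin{theorem}\label{thm:moments}
Assume the randomized Exponential Time Hypothesis. There is an absolute constant $C$ such that for all $\beta\in(0,1)$ and $c\ge C/\sqrt{1-\beta}$ there is a constant $B$ for which the following holds. Let
\[
\sigma=\frac{C}{c^2\sqrt{1-\beta}}
\]
and fix $\gamma>0$. No randomized algorithm running in time $d^{(\log d)^{1-\gamma}}$, given samples from any $(\beta,c,\sigma)$-instance whose target $\ell$ is a unit vector, outputs with probability at least $1/2$ a list of at most $\sqrt d$ vectors that contains one within distance $1/2$ of $\ell$.

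This remains true if the inliers are promised to satisfy $\E r^4\le4(\E r^2)^2$ and if, for every $k\ge1$, the inequality $\E\iprod{X,v}^{2k}\le(Bk)^{Bk}\norm v^{2k}$ has an SoS proof of degree $2k$.
\end{theorem}

Thus for fixed $\beta$, efficient algorithms incur error $\Omega(c^2\sigma)$ where $O(c\sigma)$ is possible.

Our results have limits. The hard instances have nonzero noise, and for fixed $\beta$ and $c$ the gap we prove is finite. We do not know whether the noiseless problem is NP-hard. In Theorem~\ref{thm:moments} the gap is only polynomial in $c$, and the inlier covariance lies between $\Omega(c^{-2})I$ and $I$ rather than being the identity. The exact isotropy in Theorem~\ref{thm:main} is obtained by adding a very rare component to a distribution with such a covariance.

\paragraph{Related Work.}

\paragraph{List Decodable Learning.}
For Gaussian covariates, Diakonikolas et al.\ \cite{DKPPS21} prove a statistical query lower bound which indicates that the exponent of $d$ must grow as $\beta\to0$. That problem is solvable in polynomial time for each fixed $\beta$. Other recent lower bounds for robust regression \cite{ABCS26,DGKPX26} also concern restricted models of computation. If one conjectures that such bounds hold for all algorithms, then the uniform distribution on a too-small Gaussian sample is a natural candidate for a hard anticoncentrated distribution. We need no conjecture of this kind. This matters because low-degree predictions can fail on problems governed by anticoncentration \cite{JV26}.

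\paragraph{Worst-Case Hardness.}
Guruswami and Raghavendra \cite{GR09} show that almost satisfiable linear systems over the reals are hard to satisfy even in small part. Hardt and Moitra \cite{HaM13} and Hopkins and Li \cite{HL19} derive hardness for robust subspace recovery and robust mean estimation from versions of the Small-Set Expansion Hypothesis. Kudria and Luo \cite{KL26} prove NP-hardness of decoding lattices and codes within the unique decoding radius, and Bhattiprolu \cite{Bha26} proves hardness of approximating the $\ell_1$--$\ell_2$ distortion of a subspace. None of these gives regression instances that satisfy a small-ball bound with a dimension-free constant.

We take the passage from Smooth Label Cover to a subspace of flat vectors from Guruswami et al.\ \cite{GRSW16} and Bri\"et, Regev and Saket \cite{BRS17}. The use of unentangled quantum proofs to obtain hardness for moments of Gaussian polynomials goes back to Barak et al.\ \cite{BBHKSZ12}. Part 1 of Theorem~\ref{thm:upper} is a noisy version of the identifiability argument in \cite{KKK19}, and part 2 follows the filter-then-regress approach of Pensia, Jog and Loh \cite{PJL20}.

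\section{Preliminaries}\label{sec:prelims}

All Euclidean spaces are finite-dimensional and real. We ignore the routine issue of representing real numbers and Gaussian samples to polynomially many bits. An instance remains an instance if we decrease $\beta$ or increase $c$ or $\sigma$.

\subsection{Hardness Toolkit}

\begin{fact}[Isolation \cite{VV86}]\label{fact:vv}
There is a randomized polynomial-time map that adds constraints to a circuit of size $m$. If the circuit is satisfiable, then with probability $\Omega(1/m)$ the result has exactly one satisfying assignment. The result has size $\tilde O(m)$ if we use Toeplitz hashing and fast polynomial multiplication.
\end{fact}

\begin{fact}[Codes \cite{STV01}]\label{fact:code}
There is a code $\mathrm{Enc}:\{0,1\}^n\to\{\pm1\}^{n_0}$ that can be encoded, and list decoded from a $1/3$-fraction of errors, in time $\poly(n)$.
\end{fact}

A Label Cover instance is a regular graph on a vertex set $U$, with a map $\pi_{e,u}:[R]\to[R']$ for each edge $e$ and endpoint $u$. A labeling $U\to[R]$ satisfies an edge if the labels of its two endpoints have the same image.

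\begin{fact}[Smooth Label Cover \cite{GRSW16}, as stated in \cite{BRS17}]\label{fact:slc}
For all $\zeta,\gamma>0$ there are constants $R,R'$, a constant $\Delta$ depending only on $\zeta$, and a polynomial-time map from circuits $\phi$ to Label Cover instances with the following properties.
\begin{enumerate}
\item From a satisfying assignment of $\phi$ one can compute in polynomial time a labeling that satisfies all edges.
\item If $\phi$ is unsatisfiable, every labeling satisfies less than a $\zeta$-fraction of the edges.
\item For each vertex $u$ and labels $a\ne a'$, at most a $\gamma$-fraction of the edges $e$ at $u$ have $\pi_{e,u}(a)=\pi_{e,u}(a')$.
\item Every fiber of every $\pi_{e,u}$ has at most $\Delta$ elements.
\item Any $\mu$-fraction of the vertices spans at least a $\mu^2/2$-fraction of the edges.
\end{enumerate}
\end{fact}

The computability in item 1 is the usual witness-preserving property of the PCP theorem. The honest labels are restrictions of the PCP proof.

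The randomized Exponential Time Hypothesis (ETH) implies, by sparsification \cite{IPZ01}, that satisfiability of 3-CNF formulas of size $m$ has no randomized algorithm running in time $2^{o(m)}$.

\begin{fact}[Best Separable State \cite{ABDFS09,HM13}]\label{fact:bss}
For every $\tau>0$ there is an algorithm that maps a circuit $\phi$ of size $m$, in time $2^{\tilde O(\sqrt m)}$, to a subspace $W\subseteq\C^N\otimes\C^N$ with $N=2^{\tilde O(\sqrt m)}$. If $\phi$ is satisfiable, $W$ contains $u\otimes u'$ for some unit vectors $u,u'$. Otherwise $\norm{\Pi_W(a\otimes a')}\le\tau$ for all unit vectors $a,a'$, where $\Pi_W$ is the orthogonal projection onto $W$.
\end{fact}

Here $W$ is the eigenspace with eigenvalue $1$ of the accepting operator of a two-prover protocol with perfect completeness and soundness $\tau^2$.

\subsection{Gaussian Toolkit}

Let $g$ be a standard Gaussian vector in a Euclidean space $V$. For $T\in\Sym^j(V)$, let $I_j(T)$ be the corresponding element of the $j$th Wiener chaos, normalized so that $\E I_j(T)^2=\norm T^2$. The map $I_j$ is linear, and chaoses of different orders are orthogonal. For a unit vector $u$ we have $I_j(u^{\otimes j})=H_j(\iprod{g,u})$, where $H_j$ is the normalized Hermite polynomial. The \emph{flattenings} of $T$ are the linear maps $V^{\otimes i}\to V^{\otimes(j-i)}$ that it defines for $0<i<j$.

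\begin{fact}[Fourth moment theorem \cite{NP05,PT05}]\label{fact:clt}
Fix $D$ and let $Y_n=\sum_{j=1}^DI_j(T_{n,j})$. Suppose that each $\norm{T_{n,j}}$ converges as $n\to\infty$ and that the operator norms of all flattenings tend to $0$. Then $Y_n$ converges in law to a centered Gaussian, possibly of variance zero.
\end{fact}

The usual hypothesis is that the contractions of $T_{n,j}$ with itself tend to $0$. The norm of a contraction is at most $\norm{T_{n,j}}$ times the operator norm of a flattening.

\begin{fact}[SoS hypercontractivity \cite{KOTZ14}]\label{fact:hyper}
For a polynomial $f$ of degree at most $D$ in independent standard Gaussians, the form $(2k-1)^{kD}(\E f^2)^k-\E f^{2k}$ is a sum of squares in the coefficients of $f$.
\end{fact}

The version for random signs gives this one by the central limit theorem, since the SoS cone is closed.

\subsection{Organization}

Section~\ref{sec:overview} defines gadgets and derives Theorem~\ref{thm:main} from two lemmas. The first, on chaining gadgets, is proved in Section~\ref{sec:chain}. The second, which builds a gadget from Label Cover, is proved in Section~\ref{sec:lc}. Section~\ref{sec:moments} builds a different gadget and proves Theorem~\ref{thm:moments}. The appendices contain the upper bounds and the case of Gaussian noise.

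\section{Technique Overview: Cancelling Noise with Proofs}\label{sec:overview}

We identify an example $(X,y)$ with the linear form $(\lambda,\theta)\mapsto\iprod{X,\theta}-\lambda y$. We need a random form that nearly vanishes at $(1,\ell)$ with probability $\beta$, and that is rarely small at $(0,\theta)$ for any unit vector $\theta$. The target $\ell$ will encode the unique satisfying assignment of a circuit, and the reduction has to sample the form without knowing it.

Let $s$ be an encoding of the assignment, and let $v$ be the corresponding block of variables. The form $\iprod{g,v}$ with Gaussian $g$ is anticoncentrated. But it does not vanish at $v=s$, so it adds as much noise as it adds anticoncentration. We would like to subtract the unknown number $\iprod{g,s}$.

For each possible value $b$, the statement ``$\iprod{g,s}\approx b$'' is in NP. We introduce a block of auxiliary variables to hold a proof of this statement, and a random form in these variables with mean zero. At a valid proof, the form equals $1$ with probability $1-q$. If the statement is false, the form behaves like centered noise at every point of the block. Multiplying by $b$ and summing over $b$ gives a form that usually equals $\iprod{g,s}$ at the honest proofs. Since the assignment is unique, the false statements cannot be used to cancel $\iprod{g,v}$ for other vectors $v$.

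The auxiliary variables now lack anticoncentration. However, we can scale them so that they carry only a $\rho$-fraction of the norm of the target. Noise added to them is then smaller by a factor $\rho$, and we cancel it in turn with a second layer of proofs. After $K$ layers the noise is $\rho^K$ and the inlier fraction is $(1-q)^K$. The main point is that the anticoncentration constant is $O(1/(\rho\sqrt q))$, independent of $K$.

The following definition describes one layer.

\begin{definition}[Gadget]\label{def:gadget}
Let $s$ be a unit vector in a Euclidean space $\cH$. Let $q\in(0,1/2]$, $\Lambda\ge1$ and $\delta\in(0,1)$. A \emph{$(q,\Lambda,\delta)$-gadget for $(\cH,s)$} consists of a Euclidean space $\cH'$, a unit vector $s'\in\cH'$, a random linear map $L$ from $\R\oplus\cH\oplus\cH'$ to a Euclidean space, and an event $\cG$ of probability at least $1-q$, such that:
\begin{enumerate}
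\item[(G1)] $\E\big[\norm{L(1,s,s')}^4\mid\cG\big]\le\delta^4$.
\item[(G2)] $\E\norm{L(0,v,h)}^2\le16\big(\norm v^2+\norm h^2/q\big)$ for all $v\in\cH$ and $h\in\cH'$.
\item[(G3)] If $\norm v=1$ and $\norm h\le\Lambda$, then $\Pr\big[\norm{L(0,v,h)}\le t\mid\cG\big]\le512t^2+\delta$ for all $t>0$.
\end{enumerate}
The \emph{output} of the gadget is $(\cH',s')$. Its \emph{public part} is $\cH'$ together with a sampler for $L$.
\end{definition}

\begin{lemma}[Chaining]\label{lem:chain}
Let $K\ge0$, $\rho\in(0,1/4]$ and $q\in(0,1/2]$, and put $\kappa=\rho\sqrt q/9$. Let $s_0$ be a unit vector in $\cH_0$. Suppose that for $j=1,\dots,K$ we have a $(q,2/\rho,\rho^{K+1})$-gadget for $(\cH_{j-1},s_{j-1})$ with output $(\cH_j,s_j)$. Then there is a
\[
\big((1-q)^K,\ 500/\kappa,\ 2\kappa\rho^K\big)\text{-instance}
\]
on $\cH_0\oplus\dots\oplus\cH_K$, whose target $\ell$ is a unit vector, with the following properties.
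\begin{enumerate}
\item It can be sampled efficiently using only the public parts of the gadgets.
\item The inliers satisfy $\E X=0$, $\E XX^T\preceq I/2$ and $\E r^4\le3.9\,(\E r^2)^2$.
\item From any vector within distance $1/2$ of $\ell$ one can compute $\hat s$ with $\norm{\hat s-s_0}^2\le4/15$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Label Cover gadget]\label{lem:lcgadget}
Fix $q,\Lambda,\delta$. Suppose that we are given a circuit $\phi$ with a unique satisfying assignment $w$, a subspace $\cH\subseteq\R^N$, and a circuit that computes a unit vector $s\in\cH$ from $w$. In polynomial time, and without knowing $w$, we can construct the public part of a $(q,\Lambda,\delta)$-gadget for $(\cH,s)$, with $\cH'$ a subspace of some $\R^{N'}$, and a circuit that computes $s'$ from $w$.
\end{lemma}

These two lemmas give the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $c_0=18000$ and $C=4c_0^2$. Let $\rho=1/4$, choose a rational $q$ with $(c_0/c)^2\le q\le2(c_0/c)^2$, and let $K=\lfloor\ln(1/\beta)/(2q)\rfloor$. Then $q\le1/2$ and $\kappa=\sqrt q/36$. We have
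\[
(1-q)^K\ge e^{-2qK}\ge\beta,\qquad \frac{500}\kappa=\frac{c_0}{\sqrt q}\le c,\qquad 2\kappa\rho^K\le8\kappa\,\beta^{1/(2q)}\le\sigma .
\]

Let $\phi$ be a circuit with a unique satisfying assignment $w$. Take $\cH_0=\R^{n_0}$ and $s_0=\mathrm{Enc}(w)/\sqrt{n_0}$. Apply Lemma~\ref{lem:lcgadget} $K$ times, each time to the output of the previous gadget. This takes polynomial time because $K$ is a constant. By Lemma~\ref{lem:chain}, we can then sample a $(\beta,c,\sigma)$-instance.

Run the assumed algorithm on it. With probability at least $1/2$, some element of its list yields $\hat s$ with $\norm{\hat s-s_0}^2\le4/15$. Each coordinate in which $\hat s$ has the wrong sign contributes at least $1/n_0$ to this squared distance. So the signs of $\hat s$ differ from $\mathrm{Enc}(w)$ in less than a third of the positions. We list decode every element and test the results against $\phi$, which finds $w$. By Fact~\ref{fact:vv}, this gives $\mathsf{NP}=\mathsf{RP}$.

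It remains to make the inliers isotropic. Let $\Sigma\preceq I$ be their covariance and let $\nu=2^{-d}$. With probability $\nu$, replace an inlier by $(X',\iprod{X',\ell})$, where $X'$ is a centered Gaussian with covariance $(I-(1-\nu)\Sigma)/\nu\succeq I$. The new inliers have covariance exactly $I$ and are still $c$-anticoncentrated. For large $d$ they satisfy $\E r^4\le4(\E r^2)^2$. Polynomially many samples from the new instance are within statistical distance $o(1)$ of samples from the old one. Hence an algorithm for the isotropic case succeeds on the old instance with probability $1/2-o(1)$, which suffices.
\end{proof}

\section{Chaining for Exponential Gaps}\label{sec:chain}

In this section we prove Lemma~\ref{lem:chain}. Put $\delta=\rho^{K+1}$. Draw the maps $L_1,\dots,L_K$ of the gadgets independently, and let $\cG$ be the intersection of their events $\cG_j$. Then $\Pr[\cG]\ge(1-q)^K$. Given $\cG$, the map $L_j$ has the same law as it has given $\cG_j$.

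For $\lambda\in\R$ and $\theta=(\theta_0,\dots,\theta_K)\in\cH_0\oplus\dots\oplus\cH_K$, define
\[
\Phi(\lambda,\theta)=\Big(\big(L_j(\rho^{j-1}\lambda,\ \theta_{j-1},\ \theta_j/\rho)\big)_{j=1}^K,\ \ \theta_K,\ \ \delta\theta\Big).
\]
Let $g$ be an independent standard Gaussian vector in the target space of $\Phi$. Define $(X,y)$ by the identity
\begin{equation}\label{eq:sample}
\iprod{X,\theta}-\lambda y=\kappa\,\iprod{g,\Phi(\lambda,\theta)}\qquad\text{for all }\lambda,\theta.
\end{equation}
This uses only the public parts of the gadgets. Let $P_{\rm in}$ be the law of $(X,y)$ given $\cG$. By the symmetry of $g$, it has $\E X=0$. Put
\[
\theta^*=(s_0,\rho s_1,\dots,\rho^Ks_K),\qquad\text{so that}\qquad 1\le\norm{\theta^*}^2\le16/15 .
\]
We verify the claims with $\theta^*$ as the target and normalize at the end. All probabilities and expectations below are conditional on $\cG$.

\paragraph{Noise.}
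Given $\Phi$, the noise $r=y-\iprod{X,\theta^*}$ is a centered Gaussian of variance $\kappa^2Q$, where
\[
Q=\norm{\Phi(1,\theta^*)}^2=\sum_{j=1}^K\rho^{2(j-1)}\norm{L_j(1,s_{j-1},s_j)}^2+\rho^{2K}+\delta^2\norm{\theta^*}^2 .
\]
Thus $Q\ge\rho^{2K}$. By (G1) and the triangle inequality,
\[
(\E Q^2)^{1/2}\le\rho^{2K}+\tfrac{32}{15}\delta^2\le\tfrac{17}{15}\rho^{2K}.
\]
It follows that $\kappa^2\rho^{2K}\le\E r^2\le(2\kappa\rho^K)^2$ and $\E r^4=3\kappa^4\E Q^2\le3.9\,(\E r^2)^2$.

\paragraph{Covariance.}
Let $\norm\theta=1$. Conditioning on $\cG_j$ at most doubles the bound in (G2). Since $\rho^2q\le1/32$,
\begin{equation}\label{eq:cov}
\E\norm{\Phi(0,\theta)}^2\le32\sum_{j=1}^K\Big(\norm{\theta_{j-1}}^2+\frac{\norm{\theta_j}^2}{\rho^2q}\Big)+2\le\frac{34}{\rho^2q}.
\end{equation}
Hence $\E\iprod{X,\theta}^2\le34/81<1/2$. The same bound holds without the conditioning.

\paragraph{Anticoncentration.}
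Let $\norm\theta=1$. Given $\Phi$, the variable $\iprod{X,\theta}$ is a centered Gaussian with standard deviation $\kappa\norm{\Phi(0,\theta)}$. Therefore
\begin{equation}\label{eq:density}
\Pr\big[\,|\iprod{X,\theta}|\le t\,\big]\le\sqrt{\frac2\pi}\cdot\frac t\kappa\cdot\E\frac1{\norm{\Phi(0,\theta)}} .
\end{equation}

Call an index $j$ \emph{good} if $\theta_j\ne0$ and either $j=K$ or $\norm{\theta_{j+1}}\le2\norm{\theta_j}$. Every other index has $\theta_j=0$ or $\norm{\theta_j}^2<\norm{\theta_{j+1}}^2/4$. So
\[
S:=\sum_{j\text{ good}}\norm{\theta_j}^2\ge\frac34 .
\]
Set $Z_K=1$, and for good $j<K$ set
\[
Z_j=\frac{\norm{L_{j+1}(0,\theta_j,\theta_{j+1}/\rho)}^2}{\norm{\theta_j}^2}+\delta^2 .
\]
By the definition of $\Phi$, we have $\norm{\Phi(0,\theta)}^2\ge\sum_{j\text{ good}}\norm{\theta_j}^2Z_j$.

For good $j<K$ we have $\norm{\theta_{j+1}/\rho}\le(2/\rho)\norm{\theta_j}$, so (G3) applies. Since also $Z_j\ge\delta^2$,
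\[
\E Z_j^{-1/2}\le1+\int_1^{1/\delta}\Big(\frac{512}{u^2}+\delta\Big)\,du\le514 .
\]
The function $z\mapsto z^{-1/2}$ is convex, so
\[
\E\frac1{\norm{\Phi(0,\theta)}}\le\frac1{\sqrt S}\sum_{j\text{ good}}\frac{\norm{\theta_j}^2}{S}\,\E Z_j^{-1/2}\le\frac{514}{\sqrt{3/4}}<600 .
\]
By \eqref{eq:density}, the inliers are $(500/\kappa)$-anticoncentrated.

\paragraph{Normalization.}
The number $\norm{\theta^*}=(\sum_j\rho^{2j})^{1/2}$ is known. Divide all labels by it. The target becomes $\ell=\theta^*/\norm{\theta^*}$, and the noise does not increase. If $\norm{\hat\ell-\ell}\le1/2$, then the $\cH_0$-component $\hat s$ of $\norm{\theta^*}\hat\ell$ satisfies $\norm{\hat s-s_0}^2\le\norm{\theta^*}^2/4\le4/15$. This proves Lemma~\ref{lem:chain}. \qed

\section{A Gadget from Smooth Label Cover}\label{sec:lc}

\subsection{Subspaces of Flat Vectors}

For $h=(h_u)_{u\in U}$ with $h_u\in\R^R$, write $\norm h^2=\E_{u\in U}\norm{h_u}_2^2$. The next lemma is essentially the soundness analysis of \cite{GRSW16,BRS17}. We include the short proof.

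\begin{lemma}\label{lem:flat}
For every $\tau\in(0,1)$ there are a constant $R$ and a polynomial-time map from circuits $\phi$ to a set $U$ and a subspace $H\subseteq(\R^R)^U$ such that:
\begin{enumerate}
\item From a satisfying assignment one can compute in polynomial time an $h\in H$ in which every $h_u$ is a standard basis vector.
\item If $\phi$ is unsatisfiable, then every $h\in H$ satisfies $\Pr_{u\in U}\big[\norm{h_u}_\infty>\tau\norm h\big]\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:slc} with $\zeta=\tau^8/2^{14}$ and $\gamma=\tau^8/(2^{14}\Delta^4)$. Let $H$ consist of those $h$ such that for every edge $e=\{u,u'\}$ and every $p\in[R']$,
\[
\sum_{a\in\pi_{e,u}^{-1}(p)}h_u(a)=\sum_{a\in\pi_{e,u'}^{-1}(p)}h_{u'}(a).
\]
The indicator of a labeling that satisfies all edges lies in $H$. This gives item 1.

Suppose that $h\in H$ violates the bound in item 2 and that $\norm h=1$. By Markov's inequality, the set $U'$ of vertices with $\norm{h_u}_\infty>\tau$ and $\norm{h_u}_2^2\le2/\tau$ has density at least $\tau/2$. So it spans at least a $\tau^2/8$-fraction of the edges. For $u\in U'$, put
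\[
S_u=\{a:|h_u(a)|>\tau/4\},\qquad S_u'=\{a:|h_u(a)|>\tau/(4\Delta)\}.
\]
Then $|S_u|\le32/\tau^3$ and $|S'_u|\le32\Delta^2/\tau^3$. Discard each edge $e$ that has an endpoint $u\in U'$ at which $\pi_{e,u}$ is not injective on $S_u'$. By smoothness, this discards at most a fraction $\gamma(32\Delta^2/\tau^3)^2=\tau^2/16$ of all edges.

Let $e=\{u,u'\}$ be a remaining edge inside $U'$. Choose $a$ with $|h_u(a)|>\tau$ and let $p=\pi_{e,u}(a)$. The other labels in the fiber of $p$ at $u$ lie outside $S'_u$, so they contribute at most $\tau/4$ in absolute value. Hence the common fiber sum exceeds $3\tau/4$ in absolute value. At $u'$, the fiber of $p$ has at most one label in $S'_{u'}$, and the others contribute at most $\tau/4$. So this fiber meets $S_{u'}$.

Now give each $u\in U'$ a uniformly random label from $S_u$. In expectation this satisfies at least a fraction $(\tau^2/16)(\tau^3/32)^2=\zeta$ of the edges. So $\phi$ is satisfiable.
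\end{proof}

\subsection{The Construction}

We now prove Lemma~\ref{lem:lcgadget}. Let $k=\lceil32/\delta^4\rceil$. Let $(G_i)_{i\in\cI}$ be an explicit family of polynomially many $k\times N$ matrices with entries $\pm1/\sqrt k$, such that the entries of $G_i$ are uniform and $4$-wise independent for uniform $i$. For each unit vector $v$, a direct computation gives
\begin{equation}\label{eq:jl}
\E_i\norm{G_iv}^2=1,\qquad\Var_i\norm{G_iv}^2\le2/k .
\end{equation}
Let $\cN$ be a finite $\delta/4$-net of the ball of radius $2$ in $\R^k$, contained in that ball. Its size depends only on $\delta$. Fix a polynomial-time rounding rule that computes from $w$ and $i$ a point $b_i^*\in\cN$ with
\begin{equation}\label{eq:round}
\norm{G_is-b_i^*}\le\delta/2+(\norm{G_is}-2)_+ .
\end{equation}
For $i\in\cI$ and $b\in\cN$, let $\phi_{i,b}$ be the circuit that accepts an input if it satisfies $\phi$ and the rounding rule, run on this input and $i$, returns $b$. Since $w$ is unique,
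\[
\phi_{i,b}\text{ is satisfiable}\iff b=b_i^* .
\]
Apply Lemma~\ref{lem:flat} to each $\phi_{i,b}$, with a small constant $\tau$ to be chosen below. This gives sets $U_{i,b}$ and subspaces $H_{i,b}$. Define
\[
\cH'=\bigoplus_{i\in\cI,\,b\in\cN}H_{i,b},\qquad\norm h^2=\E_i\sum_b\norm{h_{i,b}}^2 .
\]
After rescaling the coordinates, $\cH'$ is a subspace of a standard Euclidean space. Let $s'$ have in block $(i,b_i^*)$ the vector that item 1 of Lemma~\ref{lem:flat} computes from $w$, and zero in all other blocks. It is a unit vector, and it is computable from $w$ in polynomial time.

To sample $L$, draw the following.
\begin{itemize}
\item A uniform index $i\in\cI$, and a uniform vertex $u_b\in U_{i,b}$ for each $b\in\cN$.
\item Independent bits $f_{b,a}$ for $b\in\cN$ and $a\in[R]$, each equal to $1$ with probability $q$.
\end{itemize}
Put $\xi_{b,a}=1-f_{b,a}/q$. This variable has mean $0$ and variance at most $1/q$, and it equals $1$ with probability $1-q$. For $h\in\cH'$, let $z_{b,a}$ be coordinate $a$ of $h_{i,b}$ at the vertex $u_b$. Define $L(\lambda,v,h)=(A,A',A'')$ by
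\[
A=G_iv-\sum_{b,a}\xi_{b,a}z_{b,a}\,b,\qquad
A'=\lambda-\sum_{b,a}\xi_{b,a}z_{b,a},\qquad
A''=\big(f_{b,a}z_{b,a}/q\big)_{b,a}.
\]
Write $b^*=b_i^*$. For $h=s'$, exactly one of the numbers $z_{b,a}$ is nonzero, say $z_{b^*,a^*}=1$. Let $\cG$ be the event that $f_{b^*,a^*}=0$. It has probability $1-q$ for every choice of $i$ and $(u_b)$. So conditioning on $\cG$ does not change the joint law of $i$, $(u_b)$ and the bits $f_{b,a}$ with $b\ne b^*$.

\subsection{Analysis}

\paragraph{Proof of (G1).}
On $\cG$ we have $L(1,s,s')=(G_is-b^*,0,0)$. For all $x\ge0$ we have $(x-2)_+^4\le(x^2-1)^2$. By \eqref{eq:jl} and \eqref{eq:round},
\[
\E_i\norm{G_is-b_i^*}^4\le8\big((\delta/2)^4+2/k\big)\le\delta^4 .
\]

\paragraph{Proof of (G2).}
Fix $i$ and $(u_b)$. The $\xi_{b,a}$ are independent and centered, and $\norm b\le2$. So the expectation of $\norm{L(0,v,h)}^2$ over the bits is at most
\[
\norm{G_iv}^2+\frac{4+1+1}{q}\sum_{b,a}z_{b,a}^2 .
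\]
Averaging over $i$ and $(u_b)$ gives $\norm v^2+6\norm h^2/q$.

\paragraph{Proof of (G3).}
Let $\norm v=1$ and $\norm h\le\Lambda$. Put $\tau'=2\tau\Lambda/\sqrt\delta$ and $t_0=\sqrt\delta/64$. Choose $\tau$, depending only on $q,\Lambda,\delta$, so small that
\[
|\cN|\,\tau\le\delta/4,\qquad\frac{2\tau'^2}{q^2t_0^2}\le\delta/8 .
\]
We first set aside three unlikely events.
\begin{itemize}
\item By \eqref{eq:jl} and Chebyshev's inequality, $\norm{G_iv}<1/2$ has probability at most $4/k\le\delta/8$.
\item By Markov's inequality, $\sum_b\norm{h_{i,b}}^2>4\Lambda^2/\delta$ has probability at most $\delta/4$.
\item For any other $i$, apply Lemma~\ref{lem:flat} to the unsatisfiable circuits $\phi_{i,b}$ with $b\ne b^*$. The probability that $|z_{b,a}|>\tau'$ for some $b\ne b^*$ and some $a$ is at most $|\cN|\tau\le\delta/4$.
\end{itemize}
Fix $i$ and $(u_b)$ outside these events, and define
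\[
Y=\sum_{b\ne b^*}\sum_a\xi_{b,a}z_{b,a}\,(b-b^*),\qquad Z=\frac1{q^2}\sum_{b\ne b^*}\sum_af_{b,a}z_{b,a}^2 .
\]
Both are independent of $\cG$. With $\lambda=0$, the block of the satisfiable circuit cancels from the combination
\[
A-A'b^*=G_iv-Y .
\]
The left side has norm at most $\sqrt5\,\norm{L(0,v,h)}$. Also $Z\le\norm{A''}^2$. So for $t\le1/10$,
\[
\norm{L(0,v,h)}\le t\quad\Longrightarrow\quad\norm Y\ge1/4\ \text{ and }\ Z\le t^2 .
\]
Let $\mu=\E Z=q^{-1}\sum_{b\ne b^*}\sum_az_{b,a}^2$. Then
\[
\E\norm Y^2\le16\mu,\qquad\Var Z\le q^{-3}\sum_{b\ne b^*}\sum_az_{b,a}^4\le\tau'^2\mu/q^2 .
\]
Suppose that $t_0\le t\le1/10$. If $\mu\le2t^2$, Markov's inequality gives $\Pr[\norm Y\ge1/4]\le256\mu\le512t^2$. If $\mu>2t^2$, Chebyshev's inequality gives
\[
\Pr[Z\le t^2]\le\Pr[Z\le\mu/2]\le\frac{4\tau'^2}{q^2\mu}\le\frac{2\tau'^2}{q^2t_0^2}\le\delta/8 .
\]
For $t<t_0$ we use the bound at $t_0$, where $512t_0^2=\delta/8$. For $t>1/10$ there is nothing to prove. In all cases the probability is at most $512t^2+\delta/8$. Adding the $5\delta/8$ that we set aside proves (G3), and with it Lemma~\ref{lem:lcgadget}. \qed

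\section{Certifiably Bounded Moments}\label{sec:moments}

The gadget of Section~\ref{sec:lc} has large fourth moments, because each sample reads a vanishing fraction of the proof. We now replace the Label Cover proof by tensor powers of an unentangled quantum proof, which a Gaussian polynomial reads all at once.

\subsection{Subspaces of Entangled Tensors}

\begin{lemma}\label{lem:tensors}
Fix $\tau>0$ and $D\ge1$. From a circuit $\phi$ of size at most $m$ one can construct, in time $2^{\tilde O(\sqrt m)}$, a Euclidean space $V$ and subspaces $W_j\subseteq\Sym^j(V)$ for $1\le j\le D$ such that:
\begin{enumerate}
\item If $\phi$ is satisfiable, there is a unit vector $\psi\in V$ with $\psi^{\otimes j}\in W_j$ for all $j$.
\item Otherwise, every flattening of every $T\in W_j$ has operator norm at most $\tau\norm T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $W$ from Fact~\ref{fact:bss}. Let $V$ be the real space of Hermitian operators on $\C^N\otimes\C^N$, with the Hilbert--Schmidt inner product. Then $V^{\otimes j}$ is the space of Hermitian operators on $j$ copies of $\C^N\otimes\C^N$. Let $W_1=V$. For $j\ge2$, let $\Pi$ act as $\Pi_W$ on the first register of the first copy and the second register of the last copy. Put
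\[
W_j=\{T\in\Sym^j(V):\Pi T=T\}.
\]
If $u\otimes u'\in W$, then $\psi=uu^*\otimes u'u'^*$ proves item 1.

For item 2, let $T\in W_j$, and let $S\in V^{\otimes i}$ and $S'\in V^{\otimes(j-i)}$ be unit vectors with $0<i<j$. Since $T$ is Hermitian, $T=T\Pi$. Hence
\[
\iprod{T,S\otimes S'}^2\le\norm T^2\,\norm{\Pi(S\otimes S')}^2=\norm T^2\,\Tr\big(\Pi\,(S^2\otimes S'^2)\big).
\]
The operators $S^2$ and $S'^2$ are density matrices, and the two registers on which $\Pi$ acts lie on opposite sides. So the trace is an average of numbers $\norm{\Pi_W(a\otimes a')}^2\le\tau^2$.
\end{proof}

\subsection{A Gadget from Wiener Chaos}

\begin{lemma}\label{lem:chaosgadget}
Fix $q,\Lambda,\delta$. There are a constant $D$ and a function $M=M(m)=2^{\tilde O(\sqrt m)}$ with the following property. Let $(\phi_b)_{b\in\cB}$ be circuits of size at most $m$, of which exactly one, $\phi_{b^*}$, is satisfiable. In time $\poly(M|\cB|)$ we can construct the public part of a $(q,\Lambda,\delta)$-gadget for $(\R^\cB,e_{b^*})$ with $|\cB|+\dim\cH'\le M|\cB|$. The entries of its map $L$ are polynomials of degree at most $D$ in independent standard Gaussians.
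\end{lemma}

\begin{proof}
Let $J\subseteq\R$ have Gaussian measure $q/4$, and let $F=1-(4/q)\mathbf 1_J$. For a standard Gaussian $x$ we have $\E F(x)=0$ and $\E F(x)^2\le4/q$. Truncate the Hermite expansion of $F$ to a polynomial $p=\sum_{j=1}^Dp_jH_j$ with $\E(p(x)-F(x))^2\le q\delta^2/16$. Then
\begin{equation}\label{eq:poly}
\Pr\big[\,|p(x)-1|\le\delta/2\,\big]\ge1-q/2,\qquad\alpha^2:=\sum_jp_j^2\le4/q .
\end{equation}
Apply Lemma~\ref{lem:tensors} to each $\phi_b$, with a small constant $\tau$, to get $V_b$ and $W_{b,j}$. Put $\cH'=\bigoplus_{b,j}W_{b,j}$. Let $s'$ have the components $(p_j/\alpha)\psi^{\otimes j}$ in $W_{b^*,j}$, and zero elsewhere. It is a unit vector.

Draw independent standard Gaussians $g_b\in V_b$. For $h\in\cH'$, let $\Xi_b=\alpha\sum_jI_j(h_{b,j})$, evaluated at $g_b$. Define
\[
L^\circ(\lambda,v,h)=\Big(\big(v_b-\Xi_b\big)_{b\in\cB},\ \ \lambda-\sum_b\Xi_b\Big).
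\]
Let $L$ consist of two independent copies of $L^\circ$. Let $\cG$ be the event that $|p(\iprod{g_{b^*},\psi})-1|\le\delta/2$ in both copies. By \eqref{eq:poly}, $\Pr[\cG]\ge1-q$.

At $(1,e_{b^*},s')$ we have $\Xi_{b^*}=p(\iprod{g_{b^*},\psi})$ and $\Xi_b=0$ for $b\ne b^*$. So on $\cG$ the vector $L(1,e_{b^*},s')$ has at most four nonzero entries, each at most $\delta/2$ in absolute value. This proves (G1). The $\Xi_b$ are independent and centered, so
\[
\E\norm{L(0,v,h)}^2=2\norm v^2+4\alpha^2\norm h^2,
\]
which proves (G2).

For (G3), let $\norm v=1$ and $\norm h\le\Lambda$. The inner product of $L^\circ(0,v,h)$ with $(v,-v_{b^*})$ equals $1-Y$, where
\[
Y=\sum_{b\ne b^*}(v_b-v_{b^*})\,\Xi_b .
\]
Thus $|1-Y|\le\sqrt2\,\norm{L^\circ(0,v,h)}$, and $Y$ does not depend on $g_{b^*}$. We can write $Y=\sum_{j=1}^DI_j(T_j)$ over the space $\bigoplus_{b\ne b^*}V_b$, where $T_j$ is block diagonal with blocks $\alpha(v_b-v_{b^*})h_{b,j}$. So $\norm{T_j}\le2\alpha\Lambda$. By Lemma~\ref{lem:tensors}, every flattening of $T_j$ has operator norm at most $2\alpha\Lambda\tau$.

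We claim that if $\tau$ is small enough in terms of $D,\alpha,\Lambda,\delta$, then
\begin{equation}\label{eq:noatom}
\Pr\big[\,|1-Y|\le u\,\big]\le2u+\delta/2\qquad\text{for all }u>0 .
\end{equation}
Otherwise there are counterexamples $(Y_n,u_n)$ with $\tau_n\to0$ and $u_n\le1/2$. Pass to a subsequence along which $u_n\to u$ and the norms of the tensors converge. By Fact~\ref{fact:clt}, $Y_n$ converges in law to a centered Gaussian $Y_\infty$. On $[1/2,3/2]$, every centered Gaussian has density below $1/2$. Hence
\[
\limsup_n\Pr\big[\,|1-Y_n|\le u_n\,\big]\le\Pr\big[\,|1-Y_\infty|\le u\,\big]\le u,
\]
which is a contradiction.

The variables $Y$ of the two copies are independent of each other and of $\cG$. By \eqref{eq:noatom},
\[
\Pr\big[\norm{L(0,v,h)}\le t\mid\cG\big]\le\big(2\sqrt2\,t+\delta/2\big)^2\le16t^2+\delta .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moments}}

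Choose a rational $q$ with $(1-\beta)/4\le q\le(1-\beta)/2$. Let $K=1$ and $\rho=4500/(c\sqrt q)$, so that $500/\kappa=c$. If $C$ is large enough, then $\rho\le1/4$ and $2\kappa\rho\le\sigma$. Lemmas~\ref{lem:chaosgadget} and~\ref{lem:chain} now turn any family $(\phi_b)_{b\in\cB}$ with exactly one satisfiable member into a $(\beta,c,\sigma)$-instance of dimension $d\le M|\cB|$.

\paragraph{The moment certificates.}
By \eqref{eq:sample}, $f=\iprod{X,\theta}$ is a polynomial of degree at most $D+1$ in independent Gaussians, and its coefficients are linear in $\theta$. By the unconditional form of \eqref{eq:cov}, $\E f^2\le\norm\theta^2$. Since $\Pr[\cG]\ge1/2$,
\[
\E[f^{2k}\mid\cG]\le2\E f^{2k}\le2(2k-1)^{k(D+1)}(\E f^2)^k\le2(2k-1)^{k(D+1)}\norm\theta^{2k}.
\]
Each difference is a sum of squares in $\theta$. The first is a nonnegative average of the squares $f^{2k}$. The second is Fact~\ref{fact:hyper}. The third follows from an inequality between positive semidefinite quadratic forms. This gives the promised certificates, with $B$ depending only on $D$.

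\paragraph{The search.}
Suppose that an algorithm as in the theorem exists. Each vector in its list yields a vector $\hat s\in\R^\cB$, and we record the index of the basis vector nearest to $\hat s$. If $\norm{\hat s-e_{b^*}}^2\le4/15$, this index is $b^*$. So a run records at most $\sqrt{M|\cB|}$ indices, and they include $b^*$ with probability at least $1/2$.

Run the algorithm $O(\log m)$ times, and keep the indices recorded in at least a quarter of the runs. If $|\cB|\ge64M$, we keep at most $4\sqrt{M|\cB|}\le|\cB|/2$ indices. We keep $b^*$ with probability at least $1-1/m^2$.

Now let $\phi$ be a circuit of size $m$ with a unique satisfying assignment $w$. We maintain a set $\cB$ of fewer than $64M$ strings of equal length, one of which is a prefix of $w$. In each round we extend every string by both possible bits. If there are now at least $64M$ strings, we halve the set by the procedure above, with $\phi_b$ the restriction of $\phi$ to the prefix $b$. Exactly one $\phi_b$ is satisfiable, so the procedure applies. After at most $m$ rounds, $w\in\cB$ with high probability.

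All dimensions are at most $128M^2=2^{\tilde O(\sqrt m)}$. The total time is therefore $2^{\tilde O(\sqrt m)}+2^{\tilde O(m^{1-\gamma/2})}$. By Fact~\ref{fact:vv}, satisfiability of formulas of size $m$ can then be decided in randomized time $2^{o(m)}$. This contradicts the randomized ETH. \qed

\appendix

\section{Upper Bounds}\label{app:upper}

We prove Theorem~\ref{thm:upper}. Slabs $\{x:|\iprod{x,v}|\le t\}$ have VC dimension $O(d)$. So among $N$ samples, with probability at least $0.99$, the number of inliers in every slab is within $O(\sqrt{dN})$ of its expectation.

\begin{proof}[Proof of part 1]
Take $N=O(d/\beta^4)$ samples. With probability at least $0.9$, both of the following hold.
\begin{itemize}
\item The set $S$ of inliers with $|r|\le2\sigma$ has at least $\beta N/2$ elements.
\item For all unit $v$ and all $t\ge0$, at most $\beta Nct+\beta^2N/32$ inliers have $|\iprod{X,v}|\le t$.
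\end{itemize}
Call $(\ell',S')$ a \emph{candidate} if $S'$ is a set of at least $\beta N/2$ samples on which $|y-\iprod{X,\ell'}|\le2\sigma$. Choose a maximal family of candidates whose sets have pairwise intersections of size at most $\beta^2N/16$, and output their vectors.

If the family had $k=\lceil4/\beta\rceil$ members, their sets would cover at least
\[
k\,\frac{\beta N}2-\binom k2\frac{\beta^2N}{16}\ge2N-\frac58N>N
\]
samples. So the family has at most $4/\beta$ members.

The pair $(\ell,S)$ is a candidate. By maximality, some member $(\ell',S')$ has $|S\cap S'|>\beta^2N/16$. On this intersection, $|\iprod{X,\ell-\ell'}|\le4\sigma$. If $\ell'\ne\ell$, the second property gives $4c\sigma/\norm{\ell-\ell'}\ge\beta/32$, as required.
\end{proof}

\begin{proof}[Proof of part 2]
Put $\eps=1/(32c)^2$. Markov's inequality gives $\Pr[|\iprod{X,v}|\le2]\ge3/4$, so $c\ge3/8$ and $\eps\le1/144$. Take $N=O(d^2/\eps)$ samples. With probability at least $0.9$, all of the following hold.
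\begin{itemize}
\item There are at most $2\eps N$ outliers.
\item At least $(1-3\eps)N$ samples are inliers with $\norm X^2\le d/\eps$, and the sum of $XX^T$ over these samples is at most $2NI$.
\item The sum of $|r|$ over the inliers is at most $2\sigma N$.
\item For every unit $v$, at most $N/3$ inliers have $|\iprod{X,v}|\le1/(4c)$.
\end{itemize}
The first three follow from Chebyshev's inequality. For the matrix bound we apply it in Frobenius norm, using that each truncated summand has expected squared norm at most $d^2/\eps$.

By semidefinite programming, find weights $w_i\in[0,1]$ with $\sum_iw_i\ge(1-3\eps)N$ and $\sum_iw_iX_iX_i^T\preceq2NI$. By linear programming, find $\hat\ell$ that minimizes $\sum_iw_i|y_i-\iprod{X_i,\hat\ell}|$. Let $v=\hat\ell-\ell$. Comparing the objective at $\hat\ell$ and at $\ell$ gives
\[
\sum_{i\text{ inlier}}w_i|\iprod{X_i,v}|\le4\sigma N+\sum_{i\text{ outlier}}w_i|\iprod{X_i,v}| .
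\]
The inliers with $|\iprod{X_i,v}|\ge\norm v/(4c)$ have total weight at least $(1-5\eps-1/3)N\ge N/2$. So the left side is at least $N\norm v/(8c)$. By the Cauchy--Schwarz inequality, the sum on the right is at most $2\sqrt\eps\,N\norm v=N\norm v/(16c)$. Hence $\norm v\le64c\sigma$.
\end{proof}

\section{Independent Gaussian Noise}\label{app:noise}

In our instances the noise depends on the covariates. We show here how to make it Gaussian and independent of them.

Let $c\ge2C$. Start from the instance constructed in the proof of Theorem~\ref{thm:main}, before the isotropy step, with parameters $(\sqrt\beta,\,c/2,\,\sigma_1)$. Here $\sigma_1=(2C/c)\,\beta^{c^2/(8C)}$, and the inlier covariance is at most $I/2$. Put
\[
\eps=1-\sqrt\beta\ge\frac{1-\beta}2,\qquad r_0=\sigma_1\sqrt{2/\eps},\qquad\omega^2=\frac{8r_0^2}{\eps^2},\qquad\omega_1^2=\Big(1-\frac\eps4\Big)\omega^2 .
\]
The reduction adds an independent $N(0,\omega^2)$ variable to every label.

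An inlier has $|r|\le r_0$ with probability at least $1-\eps/2\ge1/2$. Conditioned on this event, its covariates are $c$-anticoncentrated. By the Cauchy--Schwarz inequality, for every real $u$,
\[
\frac{(u-r)^2}{\omega^2}\le\frac{u^2}{\omega_1^2}+\frac{r^2}{\omega^2-\omega_1^2}.
\]
So for $|r|\le r_0$, the density of $N(r,\omega^2)$ is everywhere at least $(\omega_1/\omega)e^{-\eps/4}\ge1-\eps/2$ times the density of $N(0,\omega_1^2)$.

The new distribution therefore has a component of weight at least $\sqrt\beta\,(1-\eps/2)^2\ge\beta$ in which $X$ is $c$-anticoncentrated and $y-\iprod{X,\ell}\sim N(0,\omega_1^2)$ is independent of $X$. We take this component as the inliers. Its noise level is $\omega_1\le4\sigma_1\eps^{-3/2}$. The isotropy step applies as before, with the same noise added to the rare Gaussian component.

\end{document}
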